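\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\monster}{\mathcal U}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\Aut}{Aut}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\title{On the group configuration theorem in simple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the hyperdefinable group configuration theorem for all simple theories: every minimal group configuration comes from a hyperdefinable group acting on a hyperdefinable set. Ben Yaacov, Toma\v si\'c and Wagner had obtained an almost hyperdefinable group, and a hyperdefinable one was known under 4-amalgamation by work of de Piro, Kim and Millar. The main step uses amalgamation to show that a certain analogue of the Lascar distance is bounded by 5.
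\end{abstract}

\maketitle

\section*{Introduction}

Hrushovski's group configuration theorem \cite{Hru} says that in a stable theory, a certain pattern of dependence between six elements always comes from the action of a type-definable group. It is the main source of groups in geometric stability theory. In a simple theory canonical bases are hyperimaginaries, so the expected conclusion is a hyperdefinable group. Whether this conclusion holds is a problem which goes back to the early years of the subject (see the survey \cite{BTWsurvey}).

Two partial answers are known. Ben Yaacov \cite{BY} extracted from the configuration a hyperdefinable multivalued operation. With Toma\v si\'c and Wagner \cite{BTW}, he turned it into a group, at the price of dividing by an equivalence relation which is only a union of type-definable relations. The resulting group is called almost hyperdefinable, and its elements need not be hyperimaginaries. The action was recovered in the same category in \cite{TW}. In the other direction, de Piro, Kim and Millar \cite{dPKM} constructed a hyperdefinable group, and Kim \cite{Kim} a hyperdefinable action, under an additional hypothesis of 4-amalgamation. That hypothesis fails in some simple theories, such as that of the generic tetrahedron-free hypergraph. As far as we know, the general case has remained open.

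We solve the problem positively, with no assumption beyond simplicity (Theorem \ref{th_main}). It follows for instance that every non-trivial one-based simple theory has an unbounded hyperdefinable group (Corollary \ref{cor_onebased}).

The method comes from Simon's paper \cite{Sim} on NTP$_2$ theories. There, an amalgamation theorem is used to bound the Lascar distance over extension bases by 2 (the deduction is due to Ben Yaacov and improves on \cite{BYC}). The idea that we take from it is that amalgamation shortens chains, and thereby makes the transitive closure of a type-definable relation type-definable. We apply it to a different relation. In a group, two pairs $(g_1,g_2)$ and $(h_1,h_2)$ have the same quotient $g_1^{-1}\cdot g_2=h_1^{-1}\cdot h_2$ when they have a common left translate. Having a common translate makes sense before the group is constructed, and as in \cite{dPKM} the elements of our group will be classes of pairs. Without 4-amalgamation, we have no reason to expect this relation to be generically transitive. However, the independence theorem over $g_0$ allows us to follow a chain starting at $(g_0,g_1)$ and a chain starting at $(g_0,g_2)$ simultaneously. Doing so, we replace a chain of length $2m$ by one of length about $m$. Only the form of amalgamation which is classical in simple theories is needed.

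Section 1 recalls the facts that we use. In Section 2 we isolate an associativity condition on triples of elements and show how to rigidify it by adding parameters. This is a variant of the blow-up from \cite{Hru} and \cite{BTW}. Section 3 proves the bound on the length of chains. In Section 4 we construct the group and its action.

\section{Preliminaries}

Throughout, $T$ is a complete simple theory with monster model $\monster$, and $M,N$ are small models. An \emph{element} is a hyperimaginary, and a small tuple of elements is again an element. Juxtaposition always denotes concatenation. A \emph{hyperdefinable} set is a type-definable set of hyperimaginaries of a fixed sort. We refer to \cite{Wag} and \cite{Cas} for the basic theory.

When we \emph{work over} $M$, the model $M$ is added to all parameter sets. Thus $\dcl$, $\bdd$, types, automorphisms and independence are understood over $M$. A \emph{closed set} is a set of the form $\bdd(a)$. An element $a$ is \emph{closed} if $\dcl(a)=\bdd(a)$; this depends only on its type. Every $a$ has a \emph{closure}, that is, an element $a^+$ with $\dcl(a^+)=\bdd(a)$. We can therefore treat closed sets as elements. Two elements are \emph{interbounded} if they have the same bounded closure.

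We say that $N$ contains $e$ if $e\in\dcl(N)$. Given $e$ and $a$, there is a model $N\supseteq M$ containing $e$ with $N\ind_{Me}a$. If $e\ind_M a$, then $N\ind_M a$. We use forking calculus freely, in particular the fact that $a\in\bdd(BC)$ and $a\ind_B C$ imply $a\in\bdd(B)$.

\begin{fact}[\cite{KP}, \cite{HKP}; see also \cite{Wag}, \cite{Cas}]\label{f_basic}
Let $C$ be a closed set.
\begin{enumerate}
\item (Independence theorem) Assume that $A\ind_C B$, $d_1\ind_C A$, $d_2\ind_C B$ and $d_1\equiv_C d_2$. Then there is $d\ind_C AB$ with $d\equiv_{\bdd(AC)}d_1$ and $d\equiv_{\bdd(BC)}d_2$.
\item If $p$ is a complete type over $C$, then the set of $(a,b)$ with $a\models p$, $b$ of a given sort and $a\ind_C b$ is hyperdefinable over $C$.
\item For every $a$, the canonical base $\Cb(a/C)$ is an element of $C$. For closed $D\subseteq C$, we have $a\ind_D C$ if and only if $\Cb(a/C)\in D$. In that case $\Cb(a/C)$ and $\Cb(a/D)$ are interdefinable.
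\end{enumerate}
\end{fact}

In particular the independence theorem holds for types over a model and for types over a closed element.

\subsection{Hyperdefinable groups}

Work over $M$ and let $G$ be a hyperdefinable group. We write its law as $g\cdot h$. An element $g\in G$ is \emph{generic} if $h\cdot g\ind h$ whenever $h\in G$ and $g\ind h$. If $g$ is generic, $g\ind A$ and $h\in G\cap\dcl(A)$, then $g^{-1}$, $h\cdot g$ and $g\cdot h$ are generic and independent from $A$. A generic element which is independent from $N\supseteq M$ is generic over $N$. For all this see \cite[Chapter 4]{Wag}. We need two further results from there.

\begin{fact}[Group chunk theorem, {\cite[Theorem 4.7.1]{Wag}}]\label{f_chunk}
Let $S$ be a hyperdefinable set and $*$ a partial function to $S$ with hyperdefinable graph, defined on the independent pairs of elements of $S$. Assume that:
\begin{enumerate}
\item if $s\ind s'$, then $s*s'$ is independent from $s$ and from $s'$;
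\item if $s,s',s''$ are independent, then $(s*s')*s''=s*(s'*s'')$;
\item if $s\ind w$, then there are $s',s''$, each independent from $s$ and from $w$, with $s*s'=w=s''*s$.
\end{enumerate}
Then there are a hyperdefinable group $G$ and a hyperdefinable bijection from $S$ to the set of generic elements of $G$ which takes $*$ to the group law.
\end{fact}

\begin{fact}[{\cite[Lemma 4.4.8]{Wag}}]\label{f_subgroup}
Let $\Sigma\subseteq G$ be non-empty and hyperdefinable. Assume that $h^{-1}\cdot h'\in\Sigma$ for all independent $h,h'\in\Sigma$. Then the subgroup $H$ generated by $\Sigma$ is hyperdefinable, and $\Sigma$ contains a generic element of $H$.
\end{fact}

\section{Triangles}

In this section we work over a model $M$.

\begin{defi}
A \emph{triangle} is a triple of pairwise independent elements, each of which is bounded over the other two. It is \emph{closed} if its three vertices are closed.

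A triangle $\tau$ is a \emph{group triangle} if there are a model $N\supseteq M$ with $N\ind_M\tau$, a group $G$ hyperdefinable over $N$, and $\alpha,\beta\in G$ independent and generic over $N$, such that the vertices of $\tau$ are interbounded over $N$ with $\alpha$, $\beta$ and $\alpha\cdot\beta$ respectively.
\end{defi}

\begin{lemma}\label{lem_grouptriangle}
Being a group triangle is preserved by permuting the vertices and by replacing them with interbounded elements. If $N\supseteq M$ and $N\ind_M\tau$, then $\tau$ is a group triangle over $M$ if and only if it is one over $N$.
\end{lemma}
\begin{proof}
Put $\gamma=(\alpha\cdot\beta)^{-1}$. Any two of $\alpha,\beta,\gamma$ are independent generics, and the relation $\alpha\cdot\beta\cdot\gamma=1$ can be rotated and inverted. This gives all permutations. The statement about interbounded elements is clear.

A model which witnesses the definition over $N$ also does so over $M$, by transitivity. Conversely, let $N_1$ be a witness over $M$. Conjugating over $M\tau$, we may assume that $N_1\ind_{M\tau}N$. Then $\tau\ind_M NN_1$, and any model $N_2\supseteq NN_1$ with $\tau\ind_M N_2$ is a witness over $N$.
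\end{proof}

Let $t=\tp(k,g,u)$ be the type of a closed triangle, and let $p=\tp(g)$, $q=\tp(u)$. One should think of $t$ as saying that $u=k\cdot g$.

\begin{defi}
Let $\bar g=(g_i)_{i\in I}$ and $\bar u=(u_i)_{i\in I}$ be finite tuples. We write $\bar g\to\bar u$, and call this a \emph{link via} $k$, if the family $(k,(g_i)_{i\in I})$ is independent and $t(k,g_i,u_i)$ holds for all $i$. We call $\bar g$ the source of the link and $\bar u$ its target. The \emph{difference} of a link $(g_1,g_2)\to(u_1,u_2)$ is the closed set
\[L=\bdd(g_1g_2)\cap\bdd(u_1u_2).\]
We say that $t$ is \emph{associative} if $g_2\in\bdd(g_1L)$ for every such link.
\end{defi}

In a group, $L$ would contain $g_1^{-1}\cdot g_2=u_1^{-1}\cdot u_2$.

\begin{lemma}\label{lem_links}
\begin{enumerate}
\item Every finite independent tuple of realizations of $p$ is the source of a link.
\item If $\bar g\to\bar u$ via $k$, then $(k,(u_i)_{i\in I})$ is independent. Moreover $u_i\ind\bar g$ and $g_i\ind\bar u$ for all $i$.
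\item Let $L$ be the difference of $(g_1,g_2)\to(u_1,u_2)$. If $L'\subseteq L$ is closed and $g_2\in\bdd(g_1L')$, then $L'=L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Repeated use of the independence theorem gives $k\ind\bar g$ which has the required type over each $g_i$.

(2) The $u_i$ are independent over $k$, since $u_i\in\bdd(kg_i)$, and each of them is independent from $k$. This proves the first statement, which shows that the notion of link is symmetric in $\bar g$ and $\bar u$. Next, $u_i\ind_{g_i}\bar g$ and $u_i\ind g_i$, so $u_i\ind\bar g$. By symmetry $g_i\ind\bar u$.

(3) By (2), $g_1\ind L$. Hence $g_1g_2\ind_{L'}L$. As $L\subseteq\bdd(g_1g_2)$, we get $L\subseteq L'$.
\end{proof}

\begin{lemma}\label{lem_diff}
Assume that $t$ is associative. Let $\bar g\to\bar u$, and for $i\neq j$ let $L_{ij}$ be the difference of $(g_i,g_j)\to(u_i,u_j)$.
\begin{enumerate}
\item Both $(g_i,g_j,L_{ij})$ and $(u_i,u_j,L_{ij})$ are triangles. In particular $\tp(k,u,g)$ is associative too.
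\item If the index set is $\{0,1,2\}$, then $L_{12}=\bdd(g_1g_2)\cap\bdd(L_{01}L_{02})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{lem_links}(2), $L_{ij}$ is independent from each of $g_i,g_j,u_i,u_j$. Associativity, applied in both orders, shows that the first triple is a triangle. For the second one, we have $u_j\in\bdd(kg_j)\subseteq\bdd(g_iu_iL_{ij})$. Since $g_i\ind\bar u$, also $u_j\ind_{u_iL_{ij}}g_i$. Thus $u_j\in\bdd(u_iL_{ij})$, and likewise with $i,j$ exchanged.

(2) Let $F=\bdd(L_{01}L_{02})$, so that $F\subseteq\bdd(\bar g)\cap\bdd(\bar u)$. We have $\bar u\in\bdd(u_0F)$ and $u_0\ind\bar g$. Hence $\bar u\ind_F\bar g$, which gives $L_{12}\subseteq F$. Also $g_1\ind F$ and $g_2\in\bdd(g_1L_{12})$, so $g_1g_2\ind_{L_{12}}F$. The equality follows.
\end{proof}

\subsection{Adding parameters}

Two links with the same source may have different differences. We now remove this ambiguity.

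\begin{defi}
An associative type $t$ is \emph{left rigid} if the difference of a link $(g_1,g_2)\to(u_1,u_2)$ depends only on $(g_1,g_2)$. We then denote it by $E(g_1,g_2)$. It is \emph{right rigid} if the difference depends only on $(u_1,u_2)$.
\end{defi}

Assume that $t$ is left rigid. By Lemma \ref{lem_links}(1), $E$ is defined on all independent pairs of realizations of $p$. It is symmetric and commutes with automorphisms. By Lemma \ref{lem_diff}, for independent realizations $g_0,g_1,g_2$ of $p$ we have:
\begin{enumerate}
\item[(E1)] $(g_1,g_2,E(g_1,g_2))$ is a triangle;
\item[(E2)] $E(g_1,g_2)\subseteq\bdd(E(g_0,g_1)E(g_0,g_2))$.
\end{enumerate}

In the next lemma we write base models explicitly. Let $(k,g,u)\models t$ and let $N\supseteq M$ with $N\ind_M kgu$. Let $k^+,g^+,u^+$ be closures of $k,g,u$ over $N$, and put $t^+=\tp(k^+,g^+,u^+/N)$. Since $g\in\dcl(Ng^+)$, each realization $g_1^+$ of $\tp(g^+/N)$ determines a unique $g_1$ with $g_1^+g_1\equiv_N g^+g$. We say that $g_1$ \emph{underlies} $g_1^+$, and similarly for the other two vertices.

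\begin{lemma}\label{lem_rigid}
Assume that $t$ is associative.
\begin{enumerate}
\item The elements underlying a $t^+$-link of pairs form a $t$-link. If $L$ is the difference of the latter, then the difference of the former is $\bdd(NL)$. The type $t^+$ is associative, and it is left rigid if $t$ is.
\item If $t(k,e,v)$ holds for some $e\in\dcl(N)$ and some $v$, then $t^+$ is left rigid.
\item If $t(k,v,e)$ holds for some $e\in\dcl(N)$ and some $v$, then $t^+$ is right rigid.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(g_1^+,g_2^+)\to(u_1^+,u_2^+)$ be a $t^+$-link via $k_1^+$.

(1) The elements $k_1,g_1,g_2$ are independent over $N$, and each is independent from $N$ over $M$. So $(N,k_1,g_1,g_2)$ is independent over $M$ and we have a $t$-link. The set $\bdd(NL)$ is contained in the difference of the $t^+$-link, and $g_2^+\in\bdd(Ng_1^+L)$. We conclude by Lemma \ref{lem_links}(3).

(2) We have a $t$-link $(e,g)\to(v,u)$ via $k$. Let $L^*$ be its difference. Then
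\[v\in\bdd(Mke)\subseteq\dcl(Nk^+)\quad\text{and}\quad L^*\subseteq\bdd(Meg)\subseteq\dcl(Ng^+).\]
For $i=1,2$, let $\sigma_i\in\Aut(\monster/N)$ send $(k^+,g^+,u^+)$ to $(k_1^+,g_i^+,u_i^+)$. By the first inclusion, $\sigma_1(v)=\sigma_2(v)$; call this element $v_1$. By the second one, $\sigma_i(L^*)$ depends only on $g_i^+$. Now $(e,g_1,g_2)\to(v_1,u_1,u_2)$ is a $t$-link via $k_1$, and Lemma \ref{lem_diff}(2) gives
\[L=\bdd(Mg_1g_2)\cap\bdd(\sigma_1(L^*)\sigma_2(L^*)).\]
Thus $L$ depends only on $(g_1^+,g_2^+)$, and so does $\bdd(NL)$.

(3) Apply (2) to $\tp(k,u,g/M)$.
\end{proof}

\begin{defi}
An associative type $t=\tp(k,g,u)$ is \emph{normal} if it is left and right rigid, $k\equiv g$, and $\dcl(u)=E(k,g)$.
\end{defi}

So a normal type should be read as $u=k^{-1}\cdot g$. We will reduce to this case in the proof of Theorem \ref{th_assoc}.

\section{Amalgamation}

We still work over $M$, and we fix a normal type $t=\tp(k,g,u)$. Let $p=\tp(g)=\tp(k)$ and $r=\tp(k,g)$. In this section, \emph{pairs}, \emph{triples} and \emph{quadruples} are independent tuples of realizations of $p$. The \emph{sides} of a triple $\bar g$ are the pairs $\bar g_{ij}=(g_i,g_j)$.

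Write $\bar g\sim\bar h$ if there is $\bar u$ with $\bar g\to\bar u$ and $\bar h\to\bar u$. This relation is reflexive and symmetric, and it is hyperdefinable by Fact \ref{f_basic}(2). Let $d(\bar g,\bar h)\in\mathbb N\cup\{\infty\}$ be the distance in the graph $\sim$. It is unchanged when both tuples are permuted in the same way, and $d(\bar g_{ij},\bar h_{ij})\leq d(\bar g,\bar h)$. Our goal is to bound the finite values of $d$ on pairs.

If $\alpha\sim\beta$ are pairs, then $E(\alpha)=E(\beta)$ by right rigidity. So $E$ is constant along paths, and we can consider types over it. Write
\[\alpha\simeq\beta\iff\alpha\equiv_{E(\alpha)}\beta.\]
This also implies $E(\alpha)=E(\beta)$. For a closed set $C$, the group $\Aut(\monster/C)$ acts by isometries on the set of pairs $\alpha$ with $E(\alpha)=C$, and its orbits are the $\simeq$-classes. Therefore
\[\delta(\alpha,\beta)=\min\{d(\alpha,\beta'):\beta'\simeq\beta\}\]
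is symmetric, satisfies the triangle inequality and depends only on the $\simeq$-classes of $\alpha$ and $\beta$.

\begin{lemma}\label{lem_sametype}
If $\alpha\simeq\beta$, then $d(\alpha,\beta)\leq 2$.
\end{lemma}
\begin{proof}
Let $C=E(\alpha)$. There is $\gamma\equiv_C\alpha$ with $\gamma\ind_C\alpha\beta$, so it is enough to show that $\alpha\sim\beta$ when $\alpha\ind_C\beta$. Take a link $\alpha\to\nu=(u_1,u_2)$. As $u_1\ind\alpha$ and $u_2\in\bdd(u_1C)$, we have $\nu\ind_C\alpha$. Choose $\nu'$ with $\nu'\beta\equiv_C\nu\alpha$. The independence theorem over $C$, applied to $\nu$ and $\nu'$, gives $\nu''$ with $\alpha\to\nu''$ and $\beta\to\nu''$.
\end{proof}

The next lemma is the reason for requiring $\dcl(u)=E(k,g)$.

\begin{lemma}\label{lem_third}
Let $\bar g=(g_0,g_1,g_2)$ and $\bar h=(h_0,h_1,h_2)$ be triples. Assume that $\bar g_{0i}\models r$ and $\bar g_{0i}\simeq\bar h_{0i}$ for $i=1,2$. Then $\bar g_{12}\sim\bar h_{12}$.
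\end{lemma}
\begin{proof}
Choose $u_i$ with $t(g_0,g_i,u_i)$. Then $u_i\in E(g_0,g_i)$, so $t(h_0,h_i,u_i)$ holds as well. Hence $\bar g_{12}\to(u_1,u_2)$ via $g_0$, and $\bar h_{12}\to(u_1,u_2)$ via $h_0$.
\end{proof}

We now show that paths starting from two sides of a triple can be amalgamated into one path of the same length.

\begin{prop}\label{prop_amalg}
Let $\bar g$ be a triple and $\{i,j,l\}=\{0,1,2\}$. Let $\beta_1,\beta_2$ be pairs with $\delta(\bar g_{ij},\beta_1)\leq m$ and $\delta(\bar g_{il},\beta_2)\leq m$. Then there is a triple $\bar h$ such that $d(\bar g,\bar h)\leq m$, $\bar h_{ij}\simeq\beta_1$ and $\bar h_{il}\simeq\beta_2$.
\end{prop}
\begin{proof}
After renumbering, the two sides are $\bar g_{01}$ and $\bar g_{02}$. In the rest of the proof, $i$ ranges over $\{1,2\}$. We start with a single link.

\smallskip\noindent\emph{Claim.} Given links $\bar g_{0i}\to\nu_i$, there is a link $\bar g\to\bar u$ with $(u_0,u_i)\equiv_{\bdd(g_0g_i)}\nu_i$.

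\smallskip
Write $\nu_i=(v_i,w_i)$ and let the link be via $k_i$. As $t$ is complete, $k_1v_1\equiv_{g_0}k_2v_2$. Moreover $k_iv_i\ind_{g_0}g_i$ and $g_1\ind_{g_0}g_2$. Since $g_0$ is closed, the independence theorem over $g_0$ gives $ku_0\ind_{g_0}g_1g_2$ with $ku_0\equiv_{\bdd(g_0g_i)}k_iv_i$. Choose $u_i$ so that $ku_0u_i\equiv_{\bdd(g_0g_i)}k_iv_iw_i$. As $k\ind g_0$, we have $k\ind\bar g$. So $\bar g\to\bar u$ via $k$, which proves the claim. The argument used only that $t$ is the type of a closed triangle, so the claim also holds with sources and targets exchanged.

\smallskip
Assume now that $\bar g_{0i}\sim\gamma_i$, say $\bar g_{0i}\to\nu_i$ and $\gamma_i\to\nu_i$. Put $C_i=E(g_0,g_i)$ and take $\bar u$ as in the claim. An automorphism over $C_i$ which sends $\nu_i$ to $(u_0,u_i)$ sends $\gamma_i$ to some $\gamma_i'$ with $\gamma_i'\to(u_0,u_i)$. By the claim in the reverse direction, there is a link $\bar g'\to\bar u$ with $\bar g'_{0i}\equiv_{\bdd(u_0u_i)}\gamma_i'$. Since $C_i\subseteq\bdd(u_0u_i)$, we have found $\bar g'\sim\bar g$ with $\bar g'_{0i}\simeq\gamma_i$.

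The proposition follows by induction on $m$. For $m=0$ take $\bar h=\bar g$. For $m>0$, choose $\gamma_i\sim\bar g_{0i}$ with $\delta(\gamma_i,\beta_i)\leq m-1$, construct $\bar g'$ as above, and apply the induction hypothesis to $\bar g'$.
\end{proof}

\begin{thm}\label{th_distance}
If $\alpha,\beta$ are pairs and $d(\alpha,\beta)<\infty$, then $d(\alpha,\beta)\leq 5$.
\end{thm}
\begin{proof}
We show that for any two pairs,
\[(*)\qquad\delta(\alpha,\beta)\leq 2m\ \Longrightarrow\ \delta(\alpha,\beta)\leq m+1.\]
Choose $\gamma$ with $\delta(\alpha,\gamma)\leq m$ and $\delta(\gamma,\beta)\leq m$. By the independence theorem, there is a triple $\bar g^0$ with $\bar g^0_{12}=\alpha$ such that $\bar g^0_{01}$ and $\bar g^0_{02}$ realize $r$. Applying Proposition \ref{prop_amalg} twice, we find triples $\bar g^1$ and $\bar g^2$ with
\begin{align*}
d(\bar g^0,\bar g^1)&\leq m, & \bar g^1_{12}&\simeq\gamma, & \bar g^1_{02}&\simeq\bar g^0_{02},\\
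d(\bar g^1,\bar g^2)&\leq m, & \bar g^2_{12}&\simeq\beta, & \bar g^2_{01}&\simeq\bar g^1_{01}.
\end{align*}
Each of the sides $01$ and $02$ has changed its $\simeq$-class in at most one of the two steps. Thus $\delta(\bar g^2_{01},\bar g^0_{01})\leq m$ and $\delta(\bar g^2_{02},\bar g^0_{02})\leq m$. A third application of the proposition brings both sides back at once: there is $\bar g^3$ with
\[d(\bar g^2,\bar g^3)\leq m,\qquad\bar g^3_{01}\simeq\bar g^0_{01},\qquad\bar g^3_{02}\simeq\bar g^0_{02}.\]
By Lemma \ref{lem_third}, $\alpha\sim\bar g^3_{12}$. Since $\delta(\bar g^3_{12},\beta)\leq m$, this proves $(*)$.

Taking $m=2$, we see that $\delta\leq 4$ implies $\delta\leq 3$. By induction along a path, every finite value of $\delta$ is then at most 3. Lemma \ref{lem_sametype} gives $d\leq\delta+2$, and the theorem follows.
\end{proof}

\begin{cor}\label{cor_classes}
The equivalence relation $d(\alpha,\beta)<\infty$ on pairs is hyperdefinable. The class $[\alpha]$ of a pair $\alpha$ is therefore a hyperimaginary, and $\bdd([\alpha])=E(\alpha)$.
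\end{cor}
\begin{proof}
The relation is the fifth iterate of $\sim$. By Lemma \ref{lem_sametype}, an automorphism which fixes $E(\alpha)$ pointwise fixes $[\alpha]$. So $[\alpha]\in E(\alpha)$. Conversely, an automorphism which fixes $[\alpha]$ maps $E(\alpha)$ onto itself, because $E$ is constant along paths. A closed set has boundedly many elements of each sort, hence $E(\alpha)\subseteq\bdd([\alpha])$.
\end{proof}

\section{Groups}

\subsection{The group chunk}

We keep the setting of the previous section. Let $S$ be the hyperdefinable set of classes $[g_1,g_2]$ of pairs, and put $[g_1,g_2]^{-1}=[g_2,g_1]$. Let $U\subseteq S$ be the set of classes of realizations of $r$. It is the set of realizations of a complete type.

By Corollary \ref{cor_classes} and (E1), if $(f,f')$ is a pair, then $f'$ and $[f,f']$ are interbounded over $f$, and each is independent from $f$. Hence for pairs $(f,f_1),\ldots,(f,f_n)$,
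\[(\dagger)\qquad(f,f_1,\ldots,f_n)\text{ is independent}\iff(f,[f,f_1],\ldots,[f,f_n])\text{ is independent.}\]
Together with (E2), this shows that the classes of the three sides of a triple form a triangle.

For $s,s'\in S$, define the set
\[s*s'=\{[g_0,g_2]:(g_0,g_1,g_2)\text{ is a triple},\ [g_0,g_1]=s,\ [g_1,g_2]=s'\}.\]
The relation $w\in s*s'$ is hyperdefinable, and it implies that $(s,s',w)$ is a triangle. If $s\ind s'$, then $s*s'$ is non-empty. Indeed the independence theorem gives $g_1\ind ss'$ such that $s=[g_0,g_1]$ and $s'=[g_1,g_2]$ for some $g_0,g_2$, and $(g_0,g_1,g_2)$ is a triple by $(\dagger)$. We extend $*$ to subsets of $S$ by taking unions.

\begin{lemma}\label{lem_assoc}
If $s_1,s_2,s_3\in S$ are independent, then $(s_1*s_2)*s_3=s_1*(s_2*s_3)$.
\end{lemma}
\begin{proof}
Let $W$ be the set of classes $[f_0,f_3]$, where $(f_0,f_1,f_2,f_3)$ is a quadruple with $[f_{i-1},f_i]=s_i$ for $i=1,2,3$. It is contained in both sides. By symmetry, it is enough to show that $(s_1*s_2)*s_3\subseteq W$.

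Let $w\in s_1*s_2$ be witnessed by $(g_0,g_1,g_2)$, and let $w'\in w*s_3$ be witnessed by $(h_0,h_2,h_3)$. Then $[g_0,g_2]=w=[h_0,h_2]$. Moving a triple along a path does not change the classes of its sides. So by Proposition \ref{prop_amalg}, we may assume that $h_0h_2\equiv_{\bdd(w)}g_0g_2$.

Put $C=\bdd(ws_2)=\bdd(s_1s_2)$ and $D=\bdd(ws_3)$. Then $C\ind_w D$. By $(\dagger)$, we have $g_2\ind C$ and $h_2\ind D$, hence $g_0g_2\ind_w C$ and $h_0h_2\ind_w D$. The independence theorem over $\bdd(w)$ gives $f_0f_2\ind_w CD$, and then $f_1,f_3$, such that
\[f_0f_1f_2\equiv_C g_0g_1g_2\quad\text{and}\quad f_0f_2f_3\equiv_D h_0h_2h_3.\]
The family $(f_2,w,s_2,s_3)$ is independent, so $(f_0,f_1,f_2,f_3)$ is a quadruple by $(\dagger)$. Since $w'\in D$, this quadruple shows that $w'\in W$.
\end{proof}

\begin{lemma}\label{lem_single}
If $s,s'\in S$ are independent, then $s*s'$ is a singleton.
\end{lemma}
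\begin{proof}
We proceed in three steps. Note that by the independence theorem, any pair $(g_0,g_2)$ extends to a triple $(g_0,g_1,g_2)$ in which $(g_0,g_1)$ and $(g_1,g_2)$ have any prescribed types of pairs.

\smallskip\noindent\emph{Step 1: $v_1^{-1}*v_2$ is a singleton for independent $v_1,v_2\in U$.}

Write $v_i=[\alpha_i]$ with $\alpha_i\models r$. Let $\bar g,\bar h$ be triples with $[\bar g_{0i}]=[\bar h_{0i}]=v_i$ for $i=1,2$. By Proposition \ref{prop_amalg}, we can move both triples so that $\bar g_{0i}\simeq\alpha_i\simeq\bar h_{0i}$. Then $[\bar g_{12}]=[\bar h_{12}]$ by Lemma \ref{lem_third}.

\smallskip\noindent\emph{Step 2: $s*v$ is a singleton for independent $s\in S$ and $v\in U$.}

Write $s=[g_0,g_2]$ and extend to a triple with $r(g_1,g_0)$ and $r(g_2,g_1)$. Then $v_2=[g_2,g_1]$ lies in $U$, is independent from $s$, and satisfies
\[\text{(a)}\qquad s\in v_1^{-1}*v_2^{-1}\text{ for some }v_1\in U.\]
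Next write $v=[h_1,h_2]$ with $r(h_1,h_2)$, and extend to a triple with $r(h_1,h_0)$ and $r(h_0,h_2)$. Then $v_2=[h_1,h_0]$ lies in $U$, is independent from $v$, and satisfies
\[\text{(b)}\qquad v_2^{-1}*v\text{ meets }U.\]
By the independence theorem, a single $v_2\in U$ with $v_2\ind sv$ satisfies both (a) and (b). Take $v_1$ as in (a). As $(v_1,v_2,s)$ is a triangle, $v_1,v_2,v$ are independent. By Lemma \ref{lem_assoc},
\[s*v\subseteq(v_1^{-1}*v_2^{-1})*v=v_1^{-1}*(v_2^{-1}*v).\]
The last set is a singleton, by (b) and two applications of Step 1.

\smallskip\noindent\emph{Step 3: the general case.}

There are $v_1,v_2\in U$ with $s'\in v_1*v_2$, and we can take $v_1v_2\ind_{s'}s$. Then $s,v_1,v_2$ are independent and
\[s*s'\subseteq s*(v_1*v_2)=(s*v_1)*v_2.\]
This is a singleton by two applications of Step 2.
\end{proof}

\begin{prop}\label{prop_normal}
A closed triangle whose type is normal is a group triangle.
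\end{prop}
\begin{proof}
By Lemma \ref{lem_single}, $*$ is a function on the independent pairs of elements of $S$. We have checked conditions (1) and (2) of Fact \ref{f_chunk}. For (3), take $s'=s^{-1}*w$ and $s''=w*s^{-1}$. So we can identify $S$ with the set of generic elements of a hyperdefinable group $G$, in such a way that $[g_0,g_1]\cdot[g_1,g_2]=[g_0,g_2]$ for every triple.

Let $(k,g,u)\models t$. Take $f\models p$ with $f\ind kg$, and a model $N$ containing $f$ with $N\ind_f kg$. Then $N\ind kgu$. Put $\alpha=[f,k]$ and $\beta=[k,g]$, so that $\alpha\cdot\beta=[f,g]$. By $(\dagger)$, $f\ind\alpha\beta$, hence $N\ind\alpha\beta$. Thus $\alpha,\beta$ are independent generics over $N$. Over $N$, the elements $k,u,g$ are interbounded with $\alpha,\beta,\alpha\cdot\beta$ respectively.
\end{proof}

We can now drop normality.

\begin{thm}\label{th_assoc}
A closed triangle whose type is associative is a group triangle.
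\end{thm}
\begin{proof}
Let $(k,g,u)$ be the triangle and $t$ its type. We use Lemma \ref{lem_grouptriangle} throughout.

Take $ev\equiv_k gu$ with $e\ind_k g$. Then $e\ind kgu$, so there is a model which contains $e$ and is independent from $kgu$. Replace $M$ by that model and $k,g,u$ by closures over it. By Lemma \ref{lem_rigid}(2), we may thus assume that $t$ is left rigid. Let $E$ be the associated function.

Take $g'u'\equiv_k gu$ with $g'\ind_k g$, so that $(g',g)\to(u',u)$ via $k$. Let $\ell$ be an element with $\dcl(\ell)=E(g',g)$, and let $t'$ be the type of the closed triangle $(g',g,\ell)$. Consider a $t'$-link $(g_1,g_2)\to(\ell_1,\ell_2)$ via $g_0$. We have $\dcl(\ell_i)=E(g_0,g_i)$, so by (E2) its difference contains $E(g_1,g_2)$. By (E1) and Lemma \ref{lem_links}(3), its difference is exactly $E(g_1,g_2)$. Hence $t'$ is associative and left rigid, with the same function $E$.

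Let $N_0$ be a model containing $\ell$ with $N_0\ind g'$. As $g\equiv g'$, the independence theorem gives a model $N\ind g'g$ such that $Ng'\equiv N_0g'\equiv Ng$. In particular $g'\equiv_N g$, and $t'(g',v',e')$ holds for some $e'\in\dcl(N)$ and some $v'$. Choose closures $g'^+,g^+,\ell^+$ over $N$ so that $g'^+g'\equiv_N g^+g$. By Lemma \ref{lem_rigid}(1) and (3), their type over $N$ is associative and left and right rigid. The pair underlying $(g'^+,g^+)$ is $(g',g)$. So a link with source $(g'^+,g^+)$ has difference $\bdd(N\ell)=\dcl(N\ell^+)$, and the type is normal. By Proposition \ref{prop_normal}, $(g',g,\ell)$ is a group triangle over $N$, hence over $M$.

Finally, let $N'$ be a model containing $u'$ with $N'\ind_{u'}kgg'$. We have $u'\ind g'g$ and $u'\ind kg$. Therefore $N'$ is independent from each of the triangles $(g',g,\ell)$ and $(k,g,u)$. Over $N'$, the elements $g'$ and $k$ are interbounded. So are $\ell$ and $u$, by Lemma \ref{lem_diff}(1). It follows that $(k,g,u)$ is a group triangle over $N'$, hence over $M$.
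\end{proof}

\subsection{Group configurations}

We define configurations over a model. This is no restriction, since any base can be enlarged to a model independent from the configuration.

\begin{defi}
A \emph{group configuration} over $M$ is a tuple $(a,b,c,x,y,z)$ such that, over $M$:
\begin{enumerate}
\item $(a,b,c)$ is a triangle;
\item $x,y$ are interbounded over $a$; $y,z$ are interbounded over $b$; and $x,z$ are interbounded over $c$;
\item any three of the six elements are independent, except possibly for $\{a,b,c\}$, $\{a,x,y\}$, $\{b,y,z\}$ and $\{c,x,z\}$.
\end{enumerate}
It is \emph{minimal} if $a,b,c$ are interbounded respectively with
\[a'=\Cb(xy/\bdd(a)),\qquad b'=\Cb(yz/\bdd(b)),\qquad c'=\Cb(xz/\bdd(c)).\]
\end{defi}

Minimality is the usual normalization; without it, one could append an arbitrary independent triangle to $(a,b,c)$. It can always be achieved by replacing $a,b,c$ with $a',b',c'$. Indeed, let $W=\bdd(abc)$. Each of $x,y,z$ is independent from $W$, so $a',b',c'$ are also the canonical bases over $W$. Condition (2) holds over them. Hence $xz\ind_{a'b'}W$, which gives $c'\in\bdd(a'b')$, and similarly for $a'$ and $b'$.

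\begin{lemma}\label{lem_config}
If $(a,b,c,x,y,z)$ is a minimal group configuration, then $(a,b,c)$ is a group triangle.
\end{lemma}
\begin{proof}
We may assume that $a,b,c$ are closed. By Theorem \ref{th_assoc}, it is enough to show that $\tp(b,a,c)$ is associative. Consider a link $(a_1,a_2)\to(c_1,c_2)$, which we may take to be via $b$. Let $L$ be its difference and $W=\bdd(ba_1a_2)$. We have $yz\ind_b a$ and $a_1\ind_b a_2$. By the independence theorem over $b$, there are $y',z',x_1,x_2$ with $y'\ind W$ and
\[(a_i,b,c_i,x_i,y',z')\equiv(a,b,c,x,y,z)\qquad(i=1,2).\]
As $x_1\in\bdd(a_1y')$ and $x_1\ind a_1$, also $x_1\ind W$.

Let $F=\Cb(x_1x_2/W)$. Going through $y'$, we see that $x_2\in\bdd(x_1a_1a_2)$. So $x_1x_2\ind_{a_1a_2}W$ and $F\in\bdd(a_1a_2)$. Going through $z'$ gives $F\in\bdd(c_1c_2)$ in the same way. Thus $F\in L$. Moreover $x_2\in\bdd(x_1F)\subseteq\bdd(y'a_1F)$, hence $x_2y'\ind_{a_1F}W$. Since also $x_2y'\ind_{a_2}W$, the canonical base $\Cb(x_2y'/\bdd(a_2))$ lies in $\bdd(a_1F)$. By minimality, $a_2\in\bdd(a_1L)$.
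\end{proof}

Once the group is available, the action comes from a stabilizer argument of a standard kind (compare \cite{Zie}).

\begin{thm}\label{th_main}
Let $T$ be simple and let $(a,b,c,x,y,z)$ be a minimal group configuration over $M$. Then there are
\begin{itemize}
\item a model $N\supseteq M$ with $N\ind_M abcxyz$,
\item a group $G$ acting transitively on a set $X$, all hyperdefinable over $N$,
\item generic elements $\alpha,\beta\in G$ and an element $\xi\in X$, with $\alpha,\beta,\xi$ independent over $N$,
\end{itemize}
such that $a,b,c,x,y,z$ are interbounded over $N$ respectively with
\[\alpha,\quad\beta,\quad\beta\cdot\alpha,\quad\xi,\quad\alpha\cdot\xi,\quad\beta\cdot\alpha\cdot\xi.\]
\end{thm}
\begin{proof}
Apply Lemma \ref{lem_config}, choosing the witnessing model independent from $xyz$ over $abc$. We may then assume that $G$ is a group hyperdefinable over $M$, that $a,b\in G$ are independent generics, and that $c=b\cdot a$.

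Take $a_0c_0x_0\equiv_{\bdd(by)}acx$ with $a_0c_0x_0\ind_{by}a$. Then $c_0=b\cdot a_0$, and $(a_0,a,b,y)$ is independent. Since $x\ind by$, we have $x_0\ind aby$. Since $x_0\in\bdd(a_0y)$ and $x_0\ind a_0$, we also have $x_0\ind a_0ab$. Let $N$ be a model containing $x_0$ with $N\ind_{x_0}a_0aby$. It is independent from the configuration and from $a_0ab$.

From now on we work over $N$, and we replace $y$ by a closure. The elements $a_0,a,b$ are independent generics. Put $e=a^{-1}\cdot a_0=c^{-1}\cdot c_0$. Then
\[y\in\bdd(a_0),\qquad z\in\bdd(c_0),\qquad x\in\bdd(e).\]
The first two statements hold because $N$ contains $x_0$. They imply that $x\in\bdd(ae)\cap\bdd(ce)$. As $c\ind aa_0$, we have $a\ind_e c$, and the third statement follows.

Let $\Sigma$ be the set of products $g^{-1}\cdot g'$ such that for some $y'$,
\[gy'\equiv g'y'\equiv a_0y\quad\text{and}\quad g\ind_{y'}g'.\]
It is non-empty and hyperdefinable.

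\smallskip\noindent\emph{Claim 1.} For such $g,g',y'$, we have $g^{-1}\cdot g'\ind gy'$.

\smallskip
We have $bz\ind_y a_0$. By the independence theorem over $y'$, there is $b'z'\ind_{y'}gg'$ with $gy'b'z'\equiv g'y'b'z'\equiv a_0ybz$. Put $f=b'\cdot g$ and $f'=b'\cdot g'$. As $g\ind_{y'b'}g'$ and $\bdd(y'b')=\bdd(z'b')$, we get $f\ind_{z'b'}f'$. From $c_0\ind_z b$, we get $f\ind_{z'}b'$ and $f'\ind_{z'}b'$. Hence $b'\ind_{z'}ff'$. Since $b'\ind z'$, it follows that $b'\ind ff'$. Now $b'$ is generic, so $g=b'^{-1}\cdot f$ is independent from $ff'$, and in particular from $f^{-1}\cdot f'=g^{-1}\cdot g'$. This proves the claim, as $y'\in\bdd(g)$.

\smallskip\noindent\emph{Claim 2.} If $h,h'\in\Sigma$ are independent, then $h^{-1}\cdot h'\in\Sigma$.

\smallskip
By Claim 1 and the independence theorem, there is $gy'\ind hh'$ such that $(g,g\cdot h,y')$ witnesses $h\in\Sigma$ and $(g,g\cdot h',y')$ witnesses $h'\in\Sigma$. We have $g\cdot h\ind_{gy'}g\cdot h'$ and $g\cdot h\ind_{y'}g$. Therefore $g\cdot h\ind_{y'}g\cdot h'$, and $(g\cdot h,g\cdot h',y')$ witnesses $h^{-1}\cdot h'\in\Sigma$.

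\smallskip
By Fact \ref{f_subgroup}, $\Sigma$ generates a hyperdefinable subgroup $H$. Let $X=G/H$, and let $\eta\in X$ be the coset $a_0\cdot H$.

\smallskip\noindent\emph{Claim 3.} The elements $\eta$ and $y$ are interbounded.

\smallskip
Let $g\equiv_y a_0$, and take $g'\equiv_y a_0$ with $g'\ind_y a_0g$. Then $g^{-1}\cdot g'$ and $a_0^{-1}\cdot g'$ are in $\Sigma$, so $g\cdot H=\eta$. This shows that $\eta\in\dcl(y)$.

For the converse, let $h\in\Sigma$ be generic in $H$. After conjugating, this membership is witnessed by some $(g,g',y)$. So $g'=g\cdot h$ and $g\cdot H=\eta$, and $h\ind g$ by Claim 1. Take $g_1\equiv_\eta g$ with $g_1\ind_\eta gh$. Then $h\ind gg_1$ and $g_1^{-1}\cdot g\in H$. By genericity, $g_1^{-1}\cdot g'=(g_1^{-1}\cdot g)\cdot h$ is independent from $gg_1$. Hence $g'\ind_{g_1}g$. As $g_1\ind_\eta g$ and $\eta\in\dcl(g_1)$, we obtain $g'\ind_\eta g$. But $y\in\bdd(g)\cap\bdd(g')$, so $y\in\bdd(\eta)$.

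\smallskip
Finally put $\xi=a^{-1}\cdot\eta=e\cdot H$ and $\zeta=b\cdot\eta=c_0\cdot H$. By Claim 3, $\xi$ and $x$ are interbounded over $a$. Both lie in $\bdd(e)$, and $e\ind a$, so they are interbounded. In the same way, $\zeta$ and $z$ are interbounded over $b$ and lie in $\bdd(c_0)$ with $c_0\ind b$, so they are interbounded. The theorem holds with $\alpha=a$ and $\beta=b$.
\end{proof}

Recall that $T$ is \emph{one-based} if any two closed sets are independent over their intersection. It is \emph{non-trivial} if over some set there are three pairwise independent elements which are not independent.

\begin{cor}\label{cor_onebased}
In a one-based simple theory, every triangle is a group triangle. If the theory is non-trivial, then it has an unbounded hyperdefinable group.
\end{cor}
\begin{proof}
We may assume that the triangle is closed. Let $(g_1,g_2)\to(u_1,u_2)$ be a link with difference $L$. By one-basedness, $g_2\ind_{g_1L}u_1u_2$. As $g_2\in\bdd(g_1u_1u_2)$, we get $g_2\in\bdd(g_1L)$. So Theorem \ref{th_assoc} applies.

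For the second statement, let $a,b,c$ be pairwise independent but not independent over some set, which we can take to be a model. Put $A=\bdd(a)\cap\bdd(bc)$ and define $B$ and $C$ similarly. Since $a\ind_A bc$, the set $A$ is not bounded over the base. From $A\subseteq\bdd(bc)$ and $b\ind_B ac$, we get $A\subseteq\bdd(Bc)$. From $c\ind_C ab$, we then get $A\subseteq\bdd(BC)$. By symmetry $(A,B,C)$ is a triangle, and the group attached to it is unbounded.
\end{proof}

Our argument uses simplicity through the independence theorem, but also through canonical bases and the group chunk theorem. The amalgamation theorem of \cite{Sim} offers a substitute for the first of these in NTP$_2$ theories, and that paper also introduces the classes of types and groups for which one could hope for a similar result.

\begin{question}
Let $T$ be NTP$_2$ and assume that all sets are extension bases. Does a group configuration whose type is generically simple come from a hyperdefinable group with a generically simple generic?
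\end{question}

\end{document}
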